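\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title{Quartic forms in twenty-five variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse principle for nonsingular quartic forms over $\Q$ in
$n\ge 25$ variables, together with an asymptotic formula for a weighted
count of their integral zeros. For quartic forms with a singular locus of
affine dimension $\sigma$, the smooth Hasse principle follows when
$n-\sigma\ge25$. The best previous conditions were $n-\sigma\ge30$, due to
Marmon and Vishe \cite{MV}, and $n-\sigma\ge29$, due to Diao and Wurzinger
\cite{DW}.
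\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\Z[x_1,\dots,x_n]$ be a quartic form, and let $\sigma$ be the
dimension of the affine variety $\nabla F=0$. Thus $\sigma=0$ when $F$ is
nonsingular. One says that $F$ satisfies the smooth Hasse principle if
nonsingular zeros over $\R$ and over every $\Q_p$ imply a nonsingular zero
over $\Q$. Birch \cite{Birch} established this for
$$n-\sigma\ge 49.$$
Browning and Heath-Brown \cite{BHB} replaced $49$ by $41$, and Hanselmann
\cite{Han} replaced it by $40$. Marmon and Vishe \cite{MV} combined van der
Corput differencing with a Kloosterman refinement and reached
$$n-\sigma\ge 30.$$
Very recently, Diao and Wurzinger \cite{DW} treated forms of degree $d$
with $n-\sigma\ge2^{d+1}-3$. For quartic forms their condition is
$$n-\sigma\ge 29.$$

We save four more variables.

\begin{thm}\label{thm1}
Every quartic form with $n-\sigma\ge25$ satisfies the smooth Hasse
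principle. In particular, the Hasse principle holds for nonsingular quartic
forms over $\Q$ in at least $25$ variables.
\end{thm}

This will be deduced from an asymptotic formula. For a weight $w$ on $\R^n$
put
$$N(P)=\sum_{x\in\Z^n,\ F(x)=0}w(x/P),$$
and define
$$\mathfrak S=\sum_{q=1}^\infty\frac1{q^n}\sums_{a\bmod q}\ \sum_{x\bmod q}
e\Big(\frac{aF(x)}q\Big),\qquad
\mathfrak J=\int_{\R}\int_{\R^n}w(x)e(\theta F(x))\,dx\,d\theta .$$
Here $e(z)=e^{2\pi iz}$, and the star restricts the sum to $(a,q)=1$.

\begin{thm}\label{thm2}
Let $F$ be nonsingular and $n\ge25$. Let $w\ge0$ be smooth and compactly
supported, and suppose that $\det\nabla^2F$ does not vanish on its support.
Then $\mathfrak S$ converges absolutely, and
$$N(P)=\mathfrak S\,\mathfrak J\,P^{n-4}+O(P^{n-4-1/200}).$$
\end{thm}

Near a fraction $a/(mq)$ we difference with shifts divisible by $m$. This is
the $q$-analogue of van der Corput's method, applied to hypersurfaces by
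Heath-Brown \cite{HB94}. Its use on the minor arcs is due to Diao and
Wurzinger \cite{DW}. They bound the set of $\alpha$ lying near no such
fraction by a second moment, of the kind introduced by Jutila \cite{Jut}. If
$mq\asymp P^2L$, this gives measure $O(P^\eps L^{-2})$.

We add three things. First, the major arcs are extended to denominators as
large as $P^{107/60}$. On them we exploit the sum over the numerators, as
Kloosterman \cite{Kl} did for quadratic forms and Heath-Brown \cite{HB83}
did for cubic forms. Secondly, away from the arcs with small denominator we
reduce the exceptional measure to $O(P^\eps L^{-4})$, by means of Young's
large sieve for rationals \cite{Young}. Thirdly, we prove a mean square
estimate that gains from the numerators to both moduli $m$ and $q$. Related
averages occur in \cite{HB94,HB07,Han,MV,NV}.

The Hasse principle for nonsingular quartic forms is expected to hold for
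all $n\ge5$. Our argument stops at $25$, since the last step of Section
\ref{sec6} requires $n/6>4$.

\section{Preliminaries}

Until the end of Section \ref{sec6}, $F$ and $w$ are as in Theorem
\ref{thm2}, and $P$ is large. By a partition of unity we may assume that $w$
is supported in a small ball. The letter $\eps$ denotes an arbitrarily small
positive number, and $\eta>0$ is fixed and sufficiently small in terms of
$n$. Implied constants may depend on $F,w,\eps,\eta$. We write $|x|$ for the
maximum norm, $x\sim X$ for $X\le x<2X$, $e_q(z)=e(z/q)$, and $c_q$ for the
Ramanujan sum. A prime is called good if it exceeds a suitable constant
depending on $F$. We always decompose a modulus as
$$q=q_1q_2q_3,\qquad q_1=\prod_{p\|q}p,\qquad q_2=\prod_{p^2\|q}p^2,\qquad
q_3=c^2d,$$
with $d$ square-free. Then $d\mid c$, and $cd$ is square-full.

We have
$$N(P)=\int_{\R/\Z}S(\alpha)\,d\alpha,\qquad
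S(\alpha)=\sum_{x\in\Z^n}w(x/P)e(\alpha F(x)).$$
Define
$$K(\alpha)=\min_{q\ge1}\max\big(q,\,P^4\|q\alpha\|\big),\qquad
\mathfrak M(R)=\{\alpha\in\R/\Z:K(\alpha)\le R\}.$$
Dirichlet's theorem gives $K(\alpha)\le P^2$, and $\mathfrak M(R)$ has measure
$O(R^2P^{-4})$. If $R\le P^2/2$, then $\mathfrak M(R)$ is the disjoint union
of the arcs
$$\alpha=\frac aq+z,\qquad (a,q)=1,\qquad q\lambda\le R,\qquad
\text{where }\lambda=\max(1,P^4|z|).$$
On such an arc $K(\alpha)=q\lambda$.

Put
$$S_q(u)=\sums_{a\bmod q}\ \sum_{x\bmod q}e_q(aF(x)+u\cdot x),\qquad
I(\theta,v)=\int w(x)e(\theta F(x)-v\cdot x)\,dx.$$
Poisson summation gives
\begin{equation}\label{poisson}
\sums_{a\bmod q}S\Big(\frac aq+z\Big)=\Big(\frac Pq\Big)^n
\sum_{u\in\Z^n}S_q(u)\,I\Big(zP^4,\frac{Pu}q\Big).
\end{equation}
Since the Hessian does not vanish, stationary phase and integration by parts
show that, for any fixed $A$,
\begin{equation}\label{int}
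I(\theta,v)\ll(1+|\theta|)^{-n/2},\qquad
I(\theta,v)\ll|v|^{-A}\ \text{ if }\ |v|\ge P^{\eps}(1+|\theta|).
\end{equation}

For a form $G$, let $\sigma_p(G)$ and $\sigma_\infty(G)$ be the dimensions of
the affine variety $\nabla G=0$ over $\overline{\F}_p$ and over
$\overline\Q$. Always $\sigma_p(G)\ge\sigma_\infty(G)$. We now list the
results that we quote.

\begin{lemma}\label{deligne}
Let $p\ge5$. Let $f\in\F_p[y_1,\dots,y_\ell]$ have degree $3$ or $4$ and
nonsingular leading form $f_0$. Then $\sum_ye_p(f(y))\ll p^{\ell/2}$. If
$u\ne0$ and the hyperplane $u\cdot y=0$ is transversal to the projective
hypersurface $f_0=0$, then
$$\sum_{f(y)=0}e_p(u\cdot y)\ll p^{(\ell-1)/2}.$$
\end{lemma}

The first bound is due to Deligne \cite[Th\'eor\`eme 8.4]{Del}. The second is
a case of Katz \cite[Theorem 4]{Katz}, and is trivial for $\ell=1$.

\begin{lemma}\label{geom}
{\rm(i)} Let $p$ be good. The $h$ with $\sigma_p(h\cdot\nabla F)\ge j$ form a
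variety of bounded degree and codimension at least $j$. The variety of pairs
$(x,y)$ with $\nabla^2F(x)y=0$ has bounded degree and dimension at most $n$.

{\rm(ii)} Let $r$ be square-free. For each $p\mid r$, let
$V_p\subset\mathbb A^k_{\F_p}$ have bounded degree and codimension at least
$\delta_p$. Let $d_j$ be the product of the $p\mid r$ with $\delta_p\ge j$.
Then, for $T\ge1$,
$$\#\{x\in\Z^k:|x|\le T,\ x\bmod p\in V_p\text{ for all }p\mid r\}
\ll r^\eps\prod_{j=1}^k\max(1,T/d_j).$$
\end{lemma}

Part (i) is contained in \cite[Lemmas 1 and 3]{BHB}. Part (ii) follows from
\cite[Lemma 4]{BHB}, in which each term of the upper bound has the form
$\prod_{j>i}(T/d_j)$.

\begin{lemma}\label{cubic}
Let $W\ge0$ be smooth, with bounded support and bounded derivatives of each
order. Let $g\in\Z[x_1,\dots,x_n]$ have degree at most $3$ and cubic part
$G$. Suppose that $P^{-3}g(Px)$ has coefficients $O(H)$, where
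$1\le H\le2P$. Let $(a,q)=1$, $q\le P^2$ and $|z|\le1/(qP)$. Then, for every
integer $\zeta$ with $\sigma_\infty(G)\le\zeta\le n$,
$$\sum_xW(x/P)e\big((a/q+z)g(x)\big)\ll P^{n+\eps}\,\Xi^{\,n-\zeta}
\prod_{p\mid q}p^{\max(0,\sigma_p(G)-\zeta)},$$
where
\begin{equation}\label{Xi}
\Xi=\frac{q^{1/2}}P+(q|z|HP)^{1/2}+\frac{(q_3H)^{1/3}}{q^{1/2}}.
\end{equation}
\end{lemma}

This is a weakened form of the main estimate for cubic exponential sums in
\cite{BHB}, as recorded in \cite[Lemma 3.4]{BP}.

\begin{lemma}\label{young}
Let $\chi$ run over the primitive characters of conductor at most $D$. Then,
for any complex numbers $\beta_\chi$,
$$\sum_{\substack{r_1r_2\le N\\(r_1,r_2)=1}}
\Big|\sum_\chi\beta_\chi\chi(r_1)\overline\chi(r_2)\Big|^2
\ll(D^2+N)^{1+\eps}\sum_\chi|\beta_\chi|^2 .$$
\end{lemma}

This is the dual form of Young's inequality \cite[Theorem 1.3]{Young}.

\begin{lemma}\label{pila}
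An absolutely irreducible polynomial in $n$ variables, of bounded degree at
least $2$, has $O(T^{n-3/2+\eps})$ integral zeros with $|x|\le T$. This holds
for $T\ge1$, uniformly in the coefficients.
\end{lemma}

This follows from Pila \cite[Theorem A]{Pila}.

\begin{lemma}\label{lattice}
A lattice of index $\Delta$ in $\Z^2$ contains $O(X_1X_2/\Delta+1)$ vectors
with $(x_1,x_2)=1$, $|x_1|\le X_1$ and $|x_2|\le X_2$.
\end{lemma}

\begin{proof}
If the lattice points in the box are collinear, at most two of them have
coprime coordinates. Otherwise both successive minima with respect to the box
are at most $1$, and the box contains $O(X_1X_2/\Delta)$ lattice points.
\end{proof}

\section{The properties of the complete sums}

\begin{lemma}\label{lem31}
Let $p\ge5$, and let $g\in\F_p[y_1,\dots,y_k]$ have degree at most $3$ and
cubic part $G$. Suppose either that $1\le\ell\le k$ and
$G(y_1,\dots,y_\ell,0,\dots,0)$ is nonsingular, or that $\ell=0$ and $g=0$.
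Then there is a hypersurface $Y\subset\mathbb A^k$, defined by a form of
bounded degree, such that
$$\sum_{y\bmod p}c_p(g(y))e_p(u\cdot y)\ll
p^{k+1-\ell/2}\big(p^{-1/2}+1_Y(u)\big).$$
\end{lemma}

\begin{proof}
If $\ell=0$, take $Y$ to be $u_1=0$. Otherwise fix $y_{\ell+1},\dots,y_k$. By
Lemma \ref{deligne}, the sum over $y_1,\dots,y_\ell$ is $O(p^{\ell/2+1})$.
Define $Y$ by a nonzero form in $u_1,\dots,u_\ell$, of bounded degree, that
vanishes on the dual variety of $G(y_1,\dots,y_\ell,0,\dots,0)=0$. For
$\ell=1$ take the form $u_1$. If $u\notin Y$, the sum over
$y_1,\dots,y_\ell$ equals $p\sum_{g(y)=0}e_p(u\cdot y)$. This is
$O(p^{(\ell+1)/2})$ by Lemma \ref{deligne}.
\end{proof}

Let $F^*$ be the integral form defining the dual variety of $F=0$. It is
absolutely irreducible of degree $4\cdot3^{n-2}$. Put
$$N_d(x)=\#\{y\bmod d:\nabla^2F(x)y\equiv0\bmod d\}.$$

\begin{lemma}\label{lem32}
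The sum $S_q(u)$ is multiplicative in $q$, and
$$S_q(u)\ll q^{n/2+\eps}q_1^{1/2}(q_1,F^*(u))^{1/2}q_2
\sums_{a\bmod q_3}\ \sum_{\substack{x\bmod c\\ c\,\mid\,a\nabla F(x)+u}}
N_d(x)^{1/2}.$$
\end{lemma}

\begin{proof}
Homogeneity gives $S_q(tu)=S_q(u)$ for $(t,q)=1$. Multiplicativity now
follows from the Chinese remainder theorem. In bounding $S_p(u)$ and
$S_{p^2}(u)$ we may assume that $p$ is good. As in the last proof, Lemma
\ref{deligne} gives
$$S_p(u)\ll p^{(n+1)/2}(p,F^*(u))^{1/2}.$$
In $S_{p^2}(u)$ write $x=x_0+py$ and sum over $y$. This forces
$a\nabla F(x_0)+u\equiv0\bmod p$, which has at most $3^n$ solutions $x_0$ by
B\'ezout's theorem. Hence $S_{p^2}(u)\ll p^{n+2}$.

In $S_{q_3}(u)$ write $x=x_0+cy+cd\,y'$, with $x_0$ and $y'$ modulo $c$ and
$y$ modulo $d$. The sum over $y'$ gives a factor $c^n$ and forces
$c\mid a\nabla F(x_0)+u$. Since $d\mid c$, the sum over $y$ is then a
quadratic Gauss sum modulo $d$ with Hessian $a\nabla^2F(x_0)$. Its absolute
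value is at most $d^{n/2}N_d(x_0)^{1/2}$.
\end{proof}

\begin{lemma}\label{lem33}
Fix $q_2$ and $q_3=c^2d$. Let $B\ge c$, and put $Q=Q_1q_2q_3$. Then
$$\sum_{q_1\sim Q_1}\ \sum_{|u|\le B}|S_{q_1q_2q_3}(u)|\ll
(QB)^\eps Q^{n/2+1}B^n\big(Q_1^{1/2}+Q_1(c/B)^{3/2}\big).$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem32}, and fix $a$ and $x$. Then $u$ lies in one residue
class modulo $c$, so it takes $O((B/c)^n)$ values. By Lemma \ref{pila},
$O((B/c)^{n-3/2+\eps})$ of these satisfy $F^*(u)=0$. The sum
$$\sum_{q_1\sim Q_1}q_1^{-1/2}(q_1,F^*(u))^{1/2}$$
is $O(Q_1)$ for such $u$, and $O(B^\eps Q_1^{1/2})$ for the others. Finally
$\sum_{x\bmod c}N_d(x)\ll c^{n+\eps}$ by Lemma \ref{geom}(i).
\end{proof}

\section{Estimates for $S(\alpha)$}

In this section $m$ is $1$ or a prime, and $1\le H\le2P/m$. For $h\in\Z^n$
with $|h|\le H$, put
$$g_h(x)=\frac{F(x+mh)-F(x)}m,\qquad w_h(x)=w(x+mh/P)\,w(x),$$
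and
$$T_h(\beta)=\sum_xw_h(x/P)e(\beta g_h(x)).$$
The polynomial $g_h$ has integer coefficients and cubic part
$h\cdot\nabla F$. The coefficients of $P^{-3}g_h(Px)$ are $O(H)$.

\begin{lemma}\label{lem41}
For any finite set $\Gamma\subset\R$,
$$\sum_{\gamma\in\Gamma}\ \sum_{a\bmod m}\Big|S\Big(\frac am+\gamma\Big)\Big|^2
\ll\Big(\frac PH\Big)^n\sum_{|h|\le H}
\Big|\sum_{\gamma\in\Gamma}T_h(m\gamma)\Big|.$$
\end{lemma}

\begin{proof}
Let $f(x)=w(x/P)e(\gamma F(x))$ and $\mathcal H=[1,H]^n\cap\Z^n$. By
orthogonality,
$$\sum_{a\bmod m}\Big|S\Big(\frac am+\gamma\Big)\Big|^2
=m\sum_{\nu\bmod m}\Big|\frac1{\#\mathcal H}\sum_{F(x)\equiv\nu\bmod m}\
\sum_{h\in\mathcal H}f(x+mh)\Big|^2 .$$
Only $x\ll P$ contribute, and $O(P^n/m)$ of these satisfy
$F(x)\equiv\nu\bmod m$. By Cauchy's inequality the right side is
$$\ll\frac{P^n}{H^{2n}}\sum_{x\in\Z^n}\Big|\sum_{h\in\mathcal H}f(x+mh)\Big|^2 .$$
Now sum over $\gamma$ and expand the square.
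\end{proof}

We classify the shifts as follows. Let $r$ be a product of distinct good
primes with $r\le P^{O(1)}$. For each $h$ put
$$\delta_p=\sigma_p(h\cdot\nabla F),\qquad
d_j=\prod_{p\mid r,\ \delta_p\ge j}p,\qquad
\zeta=\#\{1\le j\le n:d_j>H\}.$$
There are $O(P^\eps)$ possible sequences $d_1\ge\dots\ge d_n$. By Lemma
\ref{geom}, the number of $|h|\le H$ with a given sequence is
\begin{equation}\label{hcount}
\ll P^\eps\prod_{j>\zeta}\frac H{d_j}.
\end{equation}
Note also that $\prod_{p\mid r}p^{\max(0,\delta_p-\zeta)}=\prod_{j>\zeta}d_j$.

\begin{lemma}\label{lem42}
Suppose that $m\alpha=a/q+z$ with $(a,q)=1$, $q\le P^2$ and $|z|\le1/(qP)$.
Then, with $\Xi$ as in \eqref{Xi},
$$S(\alpha)\ll P^{n+\eps}(H^{-1}+\Xi)^{n/2}.$$
\end{lemma}

\begin{proof}
Choose a good prime $p_0$ with $H<p_0\ll H$, and let $r$ be the product of
the good primes dividing $p_0q$. Then
$\zeta\ge\delta_{p_0}\ge\sigma_\infty(h\cdot\nabla F)$. Hence Lemma
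\ref{cubic} gives
$$T_h(m\alpha)\ll P^{n+\eps}\,\Xi^{\,n-\zeta}\prod_{j>\zeta}d_j .$$
By \eqref{hcount} we get
$\sum_h|T_h(m\alpha)|\ll P^{n+\eps}(1+H\Xi)^n$. Apply Lemma \ref{lem41} with
$\Gamma=\{\alpha\}$.
\end{proof}

\begin{lemma}\label{lem43}
{\rm(i)} If $\alpha=a/q+z$ with $(a,q)=1$ and $q\max(1,P^4|z|)\le P^{8/5}$,
then $S(\alpha)\ll P^{n+\eps}q^{-25/16}$.

{\rm(ii)} If $K(\alpha)>P^{8/5}$, then $S(\alpha)\ll P^{n-5/2+\eps}$.
\end{lemma}

\begin{proof}
For (i), use Lemma \ref{lem42} with $m=1$ and $H=q^{1/8}$. Then
$\Xi\ll H^{-1}$.

For (ii), put $Q=P^{8/5}$. Choose coprime $a_0,q_0$ with $q_0\le Q$ and
$\xi=|q_0\alpha-a_0|\le1/Q$. Since $K(\alpha)>Q$, we have $\xi>Q/P^4$. So
$m_0=(Q\xi)^{-1}$ lies in $[1,P^{4/5}]$. If $m_0$ exceeds a large multiple of
$\log P$, let $m$ be a prime in $(m_0/2,m_0]$ that does not divide $q_0$.
Otherwise let $m=1$. The lattice
$$\{(q/Q,\ Q(qm\alpha-a)):q,a\in\Z\}$$
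has determinant $1$. The pair $(q_0,ma_0)$ gives a primitive vector whose
length is at most $1$ and is $\gg1/\log P$. Hence the lattice has a basis of
vectors of length $O(\log P)$, and one of these has first coordinate
$\gg1/\log P$. We obtain coprime $a,q$ with
$$Q/\log P\ll q\ll Q\log P,\qquad|qm\alpha-a|\ll Q^{-1}\log P.$$
Now apply Lemma \ref{lem42} with $H=P^{1/5}$. Here $\Xi\ll P^{-1/5}\log P$.
\end{proof}

\begin{lemma}\label{lem44}
Suppose that $(m,q)=1$, $P\le q\le P^2$ and $z\ll P^{-4}$. Then
$$\sum_{a\bmod m}\ \sums_{b\bmod q}\Big|S\Big(\frac am+\frac bq+z\Big)\Big|^2
\ll(q_2q_3)^nP^{2n+\eps}\Big(\frac q{H^n}+P\Big(\frac q{P^2}\Big)^{n/2}\Big).$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem41}, the left side is $O((P/H)^n\sum_{|h|\le H}|U_h|)$,
where
$$U_h=\sum_xW_h(x)c_q(g_h(x)),\qquad W_h(x)=w_h(x/P)e(mzg_h(x)).$$
The derivatives of $W_h$ of order $j$ are $O(P^{-j})$. Fix a small
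$\kappa>0$. Let $r$ be the product of the primes $p\mid q_1$ with
$p>\kappa\log P$, and put $r'=q/r$. Then $r'\le q_2q_3P^{2\kappa}$. Define
$\delta_p,d_j,\zeta$ with this $r$, and put $k=n-\zeta$. If $k=0$, we use
$U_h\ll qP^n$. Suppose now that $k\ge1$.

We first change coordinates. Let $A$ be a lower triangular unipotent matrix,
and let $G_\ell$ be the restriction of $h\cdot\nabla F$ to the span of its
first $\ell$ columns. Let $p\mid r$ and $1\le\ell\le n-\delta_p$. By
Bertini's theorem, the discriminant of $G_\ell$ is a nonzero polynomial
modulo $p$ in the entries of $A$. Its degree is bounded. If the entries below
the diagonal are integers in $[0,\log P]$, it therefore vanishes modulo $p$
for a proportion $O(1/p+1/\log P)$ of the matrices. As $r$ has
$O(\log P/\log\log P)$ prime factors, all exceeding $\kappa\log P$, some $A$
makes all these forms nonsingular. We substitute $x=Ay$. Both $A$ and
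$A^{-1}$ have entries $O(P^\eps)$.

Fix the last $\zeta$ coordinates of $y$, in $O(P^{\zeta+\eps})$ ways, and
apply Poisson summation in $y'=(y_1,\dots,y_k)$. With $V=qP^{\kappa-1}$, the
sum over $y'$ is
$$\ll1+P^\eps\Big(\frac Pq\Big)^k\sum_{|u|\le V}
\Big|\sum_{y'\bmod q}c_q(g_h(Ay))e_q(u\cdot y')\Big| .$$
The complete sum factors over $r'$ and the primes $p\mid r$, with $u$
multiplied by a unit in each factor. We bound the factor belonging to $r'$ by
$r'^{\,k+1}$. For $p\mid r$ we apply Lemma \ref{lem31} with
$\ell=\min(k,n-\delta_p)$. This is permissible when $\ell=0$. Indeed, then
$\nabla^2F(x)h\equiv0$ identically, so $\nabla F(h)\equiv0$, whence $p\mid h$
and $g_h\equiv0\bmod p$. Since $k-\ell=\max(0,\delta_p-\zeta)$, the complete
sum is
$$\ll P^\eps r'^{\,k+1}r^{k/2+1}\prod_{j>\zeta}d_j^{1/2}
\prod_{p\mid r}\big(p^{-1/2}+1_{Y_p}(u)\big).$$
By Lemma \ref{geom}(ii),
\begin{align*}
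\sum_{|u|\le V}\prod_{p\mid r}\big(p^{-1/2}+1_{Y_p}(u)\big)
&\ll P^\eps V^k\sum_{s\mid r}\Big(\frac sr\Big)^{1/2}\Big(\frac1s+\frac1V\Big)\\
&\ll P^\eps V^k(r^{-1/2}+V^{-1})\ll P^\eps V^kr'^{\,1/2}\frac Pq .
\end{align*}
The last step uses $q\le P^2$. It follows that
$$U_h\ll P^{O(\kappa)}(q_2q_3)^nP^{\zeta+1}q^{k/2}\prod_{j>\zeta}d_j^{1/2}.$$
Summing with the help of \eqref{hcount}, we get
$$\sum_{|h|\le H}|U_h|\ll P^{n+O(\kappa)}(q_2q_3)^n
\Big(q+P\max_{1\le k\le n}\Big(\frac{Hq^{1/2}}P\Big)^k\Big).$$
Since $P\le q$, we may take $k=n$ here. As $\kappa$ is arbitrary, the lemma
follows.
\end{proof}

\section{Approximation by fractions with a factorable denominator}

In this section the parameters $L,M,Q$ satisfy
\begin{equation}\label{LMQ}
L\ge P^\eta,\qquad4L^2\le M\le P^{4/5},\qquad Q=P^2L/M\le P^{8/5}.
\end{equation}
We call a reduced fraction $a/(mq)$ admissible if $m$ is a prime in $(M,2M]$
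and
$$q\asymp Q,\qquad(m,q)=1,\qquad q_2q_3\le P^{3\eta}.$$

\begin{lemma}\label{lem51}
There is a set $\mathcal E(L,M)\subset\R/\Z$ of measure $O(P^\eps L^{-4})$
with the following property. If $K(\alpha)>P^{2+\eta}/L$ and
$\alpha\notin\mathcal E(L,M)$, then $\gg L^2/\log P$ admissible fractions lie
within $O(P^{-4})$ of $\alpha$.
\end{lemma}

\begin{proof}
The lattice $\{(s,P^4(s\alpha-a)):s,a\in\Z\}$ has determinant $P^4$ and first
minimum $K=K(\alpha)$. So it has a basis of vectors of lengths $K$ and
$O(P^4/K)$. Their first coordinates are nonzero, since both are shorter than
$P^4$, and we may take them to be positive. Considering the determinant, we
see that one of the two vectors has first coordinate comparable to its
length. Call it $e_2$, and call the other $e_1$. Let $r_i$ be the first
coordinate of $e_i$. Then there is a power of two, $Y$, such that
$$|e_1|\ll P^4/Y,\qquad|e_2|\asymp r_2\asymp Y,\qquad
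P^{2+\eta}/L\ll Y\ll P^{2-\eta}L.$$
There are $O(\log P)$ values of $Y$, and we fix one.

Let $\mathcal R$ be the set of coprime pairs $r=(r_1,r_2)$ with
$1\le r_1\ll P^4/Y$ and $r_2\asymp Y$. If $e_i$ corresponds to $(r_i,a_i)$,
then $a_1r_2-a_2r_1=\pm1$. So $r$ leaves at most two choices for $a_2$ modulo
$r_2$, and $|\alpha-a_2/r_2|\ll P^{-4}$. Each $r$ therefore arises from a set
of $\alpha$ of measure $O(P^{-4})$, and we may discard $O(P^{4+\eps}L^{-4})$
elements of $\mathcal R$.

Put $X_1=LY/P^2$ and $X_2=LP^2/Y$. Both are $\gg P^\eta$. Hence
$$\mathcal X=\{x=(x_1,x_2):x_1\sim X_1,\ x_2\sim X_2,\ (x_1,x_2)=1\}$$
has $\asymp L^2$ elements. For $x\in\mathcal X$, the vector $x_1e_1+x_2e_2$
is primitive, has length $O(P^2L)$, and has first coordinate
$s=x\cdot r\asymp P^2L$. It gives a reduced fraction $a/s$ within $O(P^{-4})$
of $\alpha$, and different $x$ give different fractions. We show in two steps
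that many of them are admissible.

\smallskip\noindent\emph{Prime factors.}
For a prime $m\in(M,2M]$, let $\mathcal B_m$ be the set of residues
$-x_2\overline{x_1}$ modulo $m$ with $x\in\mathcal X$. They are nonzero and
distinct, because $x_1,x_2<m$ and $|x_1x_2'-x_1'x_2|<4L^2<m$. Put
$$\rho_m=\frac{\#\mathcal X}{m-1},\qquad
\mu=\sum_m\rho_m\asymp\frac{L^2}{\log P}.$$
Let $f_m(r)=1_{\mathcal B_m}(r_1\overline{r_2})-\rho_m$ if $m\nmid r_1r_2$,
and let $f_m(r)=0$ otherwise. Then
$$f_m(r)=\sum_{\substack{\chi\bmod m\\ \chi\ne\chi_0}}
\beta_\chi\chi(r_1)\overline\chi(r_2),\qquad\sum_\chi|\beta_\chi|^2\le\rho_m.$$
Products of such characters to two different moduli $m,m'$ are primitive and
distinct, with conductor $mm'\le4M^2\le P^2$. Also $r_1r_2\ll P^4$. So Lemma
\ref{young} gives
\begin{equation}\label{fourth}
\sum_{r\in\mathcal R}\Big|\sum_{m<m'}f_m(r)f_{m'}(r)\Big|^2\ll P^{4+\eps}\mu^2 .
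\end{equation}
Let $Z(r)$ be the number of $m\nmid r_1r_2$ with
$r_1\overline{r_2}\in\mathcal B_m$. Only $O(1)$ primes $m$ divide $r_1r_2$, so
$$\sum_mf_m(r)=Z(r)-\mu+O(1),\qquad\sum_mf_m(r)^2\le Z(r)+\mu.$$
If $Z(r)\le\mu/2$, the inner sum in \eqref{fourth} is therefore $\gg\mu^2$.
Hence there are $O(P^{4+\eps}\mu^{-2})$ such $r$, and we discard them. For
any other $r$, more than $\mu/2$ primes $m$ divide some $x\cdot r$. Each
$x\cdot r$ has $O(1)$ such prime factors. Thus $x\cdot r$ is divisible by a
prime in $(M,2M]$ for $\gg\mu$ elements $x\in\mathcal X$.

\smallskip\noindent\emph{Square factors.}
Let $D$ be a power of two with $P^\eta/2\le D\ll P^{4/5}$. Let
$\mathcal X_D(r)$ be the set of $x\in\mathcal X$ such that
$b(x)^2\mid x\cdot r$ for some integer $b(x)\sim D$. Call $r$ bad if
$$\#\mathcal X_D(r)\ge L^2/\log^3P.$$
Let $j$ be the least integer with $D^j\ge P^{8/5}$. Then $j\ll1$ and
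$D^j\ll P^{12/5}$. Fix $\kappa$ with $0<\kappa<\eta$.

By Lemma \ref{lattice}, any given square $l^2$ divides $x\cdot r$ for
$O(L^2/l^2+1)$ elements $x\in\mathcal X$. So, for any positive integer
$B\le P^{O(1)}$, the divisor bound shows that only $O(L^2P^{-\kappa})$
elements of $\mathcal X_D(r)$ have $(b(x),B)>P^\kappa$. If $r$ is bad, we can
therefore choose $x^{(1)},\dots,x^{(j)}\in\mathcal X_D(r)$ one at a time, in
$\gg(L^2/\log^3P)^j$ ways, so that the numbers $b_i=b(x^{(i)})$ satisfy
$$\operatorname{lcm}(b_1,\dots,b_j)\ge D^jP^{-j\kappa}.$$
On the other hand, there are $O(L^{2j}D^j)$ possible tuples
$(x^{(i)},b_i)_{i\le j}$. For each of them, the conditions
$b_i^2\mid x^{(i)}\cdot r$ confine $r$ to a lattice whose index is divisible
by every $b_i^2$. By Lemma \ref{lattice}, the number of bad $r$ is
$$\ll(\log P)^{3j}D^j\big(P^{4+2j\kappa}D^{-2j}+1\big)\ll P^{12/5+O(\kappa)}.$$
Since $\kappa$ is arbitrary and $L^4\le P^{8/5}$, this is
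$O(P^{4+\eps}L^{-4})$. We discard the bad $r$, for every $D$.

\smallskip
For each remaining $r$, the sets $\mathcal X_D(r)$ together have
$O(L^2/\log^2P)$ elements. So there are $\gg\mu$ elements $x$ outside all of
them with $x\cdot r=mq$ for a prime $m\in(M,2M]$. Then $q\asymp Q$. We have
$m\nmid q$, because $P^\eta<m\le2P^{4/5}$. If $b^2\mid q$, then
$b\ll P^{4/5}$, and hence $b\le P^\eta$. Therefore $q_2q_3\le P^{3\eta}$, and
the corresponding fractions are admissible.
\end{proof}

\section{The proof of Theorem \ref{thm2}}\label{sec6}

Put $R_0=P^{107/60}$. We treat in turn $\mathfrak M(P^{1/2})$, the rest of
$\mathfrak M(R_0)$, and the complement of $\mathfrak M(R_0)$.

\subsection*{The main term}
We may assume that $\int w>0$. Take $z=0$ and $P=q^2$ in Lemma
\ref{lem43}(i), and evaluate $S(a/q)$ by Poisson summation. This gives
$\sum_{x\bmod q}e_q(aF(x))\ll q^{n-25/16+\eps}$ for $(a,q)=1$. We use this for
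the modulus $q_3$, and Lemma \ref{lem32} for $q_1q_2$, to get
$$q^{-n}S_q(0)\ll q^\eps(q_1q_2)^{1-n/2}q_3^{-9/16}.$$
There are $O(X^{1/3})$ cube-full numbers up to $X$. Hence
$\sum_qq^{1/5-n}|S_q(0)|$ converges.

On $\mathfrak M(P^{1/2})$, the terms $u\ne0$ in \eqref{poisson} are
negligible by \eqref{int}. Therefore
\begin{align}
\int_{\mathfrak M(P^{1/2})}S(\alpha)\,d\alpha
&=P^{n-4}\sum_{q\le P^{1/2}}\frac{S_q(0)}{q^n}
\int_{|\theta|\le P^{1/2}/q}I(\theta,0)\,d\theta+O(1)\notag\\
&=\mathfrak S\,\mathfrak J\,P^{n-4}+O(P^{n-4-1/10}).\label{main}
\end{align}

\subsection*{The remaining major arcs}
Divide the pairs $(q,z)$ with $P^{1/2}<q\lambda\le R_0$ into $O(\log^5P)$
blocks
$$q_1\sim Q_1,\quad q_2\sim Q_2,\quad c\sim C,\quad d\sim D,\quad
\lambda\sim\Lambda.$$
Put $K=Q_1Q_2C^2D\Lambda$, so that $P^{1/2}\ll K\le R_0$. Since $cd$ is
square-full, a block contains $O(P^\eps(Q_2CD)^{1/2})$ pairs $(q_2,q_3)$. The
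variable $z$ lies in a set of measure $O(\Lambda P^{-4})$. Let $J$ be the
integral of $S(\alpha)$ over the arcs in one block.

Suppose first that $C>K^{11/25}$. The arcs then have total measure
$$\ll P^{-4+\eps}K^2C^{-3/2}\le P^{-4+\eps}K^{67/50}.$$
Since $q>K^{22/25}$, Lemma \ref{lem43} gives
$S(\alpha)\ll P^{n+\eps}(K^{-11/8}+P^{-5/2})$. Hence
$$J\ll P^{n-4+\eps}\big(K^{-7/200}+K^{67/50}P^{-5/2}\big)\ll P^{n-4-1/60}.$$

Suppose next that $C\le K^{11/25}$, and put $B=\max(C,K/P)$. By \eqref{int},
we may restrict \eqref{poisson} to $|u|\le P^\eps B$. Then \eqref{int} and
Lemma \ref{lem33} yield
\begin{align*}
J&\ll P^{n-4+\eps}K^{1-n/2}B^n(Q_2CD)^{1/2}\big(Q_1^{1/2}+Q_1(C/B)^{3/2}\big)\\
&\ll P^{n-4+\eps}(B^2/K)^{n/2}\big(K^{3/2}C^{-1/2}+K^2B^{-3/2}\big).
\end{align*}
As $B^2\le K$, we may replace the exponent $n/2$ by $25/2$. If $B=C$, we get
$$J\ll P^{n-4+\eps}K^{-21/2}C^{47/2}\le P^{n-4+\eps}K^{-4/25}.$$
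If $B=K/P$, we get
$$J\ll P^{n-4+\eps}\big(K^{14}P^{-25}+K^{13}P^{-47/2}\big)
\ll P^{n-4-1/30+\eps}.$$
Summing over the blocks, we conclude that
\begin{equation}\label{middle}
\int_{\mathfrak M(R_0)\setminus\mathfrak M(P^{1/2})}S(\alpha)\,d\alpha
\ll P^{n-4-1/100}.
\end{equation}

\subsection*{The minor arcs}
The complement of $\mathfrak M(R_0)$ is covered by $O(\log P)$ sets
$$\Omega=\{\alpha:P^2/t<K(\alpha)\le2P^2/t\},\qquad1\le t\le P^{13/60}.$$
Such a set has measure $O(t^{-2})$. Write $L=tP^\eta=P^\tau$, so that
$\tau\le13/60+\eta$, and choose
$$M=P^{(48+23\tau)/73},\qquad Q=P^{(98+50\tau)/73}.$$
These satisfy \eqref{LMQ}, and $P^{4/3}\le Q\le P^{3/2}$. Put
$\mathcal E=\mathcal E(L,M)$.

By Lemma \ref{lem51},
$$\frac{L^2}{\log P}\int_{\Omega\setminus\mathcal E}|S(\alpha)|^2d\alpha\ll
\sum_{m,q}\ \sums_{a\bmod mq}\int_{z\ll P^{-4}}
\Big|S\Big(\frac a{mq}+z\Big)\Big|^2dz,$$
where $m,q$ run over the $O(MQ)$ pairs that occur in admissible fractions.
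We apply Lemma \ref{lem44} with $H=P/M$. Since $MQ^2P^{-4}=L^2/M$ and
$n\ge25$, we find that
\begin{align*}
\int_{\Omega\setminus\mathcal E}|S(\alpha)|^2d\alpha
&\ll\frac{P^{2n+3n\eta+\eps}}M\Big(\Big(\frac MP\Big)^{25}
+\frac PQ\Big(\frac Q{P^2}\Big)^{25/2}\Big)\\
&\ll P^{2n-(673-552\tau)/73+O(\eta)}.
\end{align*}
The measure of $\Omega$ is $O(P^{2\eta-2\tau})$, and
$$\frac{673-552\tau}{73}+2\tau=\frac{673-406\tau}{73}
\ge8+\frac{31}{2190}-6\eta.$$
So Cauchy's inequality gives, for $\eta$ small enough,
\begin{equation}\label{bulk}
\int_{\Omega\setminus\mathcal E}|S(\alpha)|\,d\alpha
\ll P^{n-4-31/4380+O(\eta)}\ll P^{n-4-1/150}.
\end{equation}

It remains to treat $\Omega\cap\mathcal E$. Put $L_i=2^iL$, and let $i_0$ be
the least index with $L_{i_0}>P^{2/5}/8$. For $0\le i<i_0$ put
$$H_i=(P/L_i)^{1/3},\qquad M_i=P/H_i,\qquad
\mathcal E_i=\mathcal E(L_i,M_i).$$
Since $2P^{1/5}\le H_i\le P^{1/3}$, condition \eqref{LMQ} holds for $L_i$ and
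$M_i$, with $P^2/H_i^2$ in place of $Q$. If
$\alpha\in\Omega\setminus\mathcal E_i$, then Lemma \ref{lem51} provides a
prime $m\le2M_i$ and coprime $a,q$ with
$$m\alpha=\frac aq+z,\qquad q\asymp\frac{P^2}{H_i^2},\qquad
q_3\le P^{3\eta},\qquad z\ll\frac1{H_iP^3}.$$
With $H=H_i$ we have $\Xi\ll H_i^{-1}+P^{\eta-1}H_i^{4/3}\ll H_i^{-1}$. So
Lemma \ref{lem42} gives
\begin{equation}\label{level}
S(\alpha)\ll P^{n+\eps}(L_i/P)^{25/6}.
\end{equation}
By Lemma \ref{lem43}(ii), the bound \eqref{level} with $i=i_0$ holds
throughout $\Omega$.

Put $\mathcal E_{-1}=\mathcal E$ and $\mathcal E_{i_0}=\emptyset$. Every
$\alpha\in\Omega\cap\mathcal E$ lies in
$\mathcal E_{i-1}\setminus\mathcal E_i$ for some $0\le i\le i_0$. The set
$\mathcal E_{i-1}$ has measure $O(P^\eps L_i^{-4})$. Hence
\begin{equation}\label{exc}
\int_{\Omega\cap\mathcal E}|S(\alpha)|\,d\alpha\ll
P^{n-4+\eps}\sum_{i\le i_0}(L_i/P)^{1/6}\ll P^{n-4-1/10+\eps}.
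\end{equation}
Theorem \ref{thm2} follows from \eqref{main}, \eqref{middle}, \eqref{bulk}
and \eqref{exc}. \qed

\section{The proof of Theorem \ref{thm1}}

Assume that $F$ has a nonsingular zero over $\R$ and over every $\Q_p$.

Suppose first that $F$ is nonsingular. The map $\nabla F$ is finite, so its
restriction to the cone $F=0$ is an immersion at a general point $x$. If
$\nabla^2F(x)y=0$, then Euler's identity gives $y\cdot\nabla F(x)=0$. So $y$
is tangent to the cone, and hence $y=0$. The real points of the cone are
Zariski dense. Thus $F$ has a real zero $x_0$ with
$\det\nabla^2F(x_0)\ne0$. Choose $w$ supported near $x_0$, with $w(x_0)>0$.
Then $\mathfrak J$ is the integral of $w/\|\nabla F\|_2$ over the real
hypersurface $F=0$, and is positive. The absolutely convergent series
$\mathfrak S$ is the product of the $p$-adic densities, and these are
positive by Hensel's lemma. Theorem \ref{thm2} now provides a nontrivial
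integral zero.

In general put $k=n-\sigma\ge25$. By Bertini's theorem, the $n\times k$
matrices $A$ for which $F(Ay)$ is a nonsingular form constitute a nonempty
Zariski open set. By the theorem of Ax and Kochen \cite{AK}, there is a
constant $p_0$ such that, for $p>p_0$, every quartic form over $\Q_p$ in more
than $16$ variables has a nontrivial zero. Let $v$ be the real place or a
prime not exceeding $p_0$. Choose a matrix $A_v$ over $\Q_v$ whose first
column is a nonsingular zero $x_v$ of $F$, and whose second column is not
orthogonal to $\nabla F(x_v)$. By the implicit function theorem, $F(Ay)$ has
a nonsingular zero over $\Q_v$ whenever $A$ is close to $A_v$.

Weak approximation now gives a rational matrix $A$ such that $F(Ay)$ is
nonsingular and has a nontrivial zero at every place. By the case already
treated, it has a rational zero $y\ne0$. Since $A^T\nabla F(Ay)\ne0$, the
point $Ay$ is a nonsingular rational zero of $F$. \qed

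\end{document}
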